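\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{d_{\rm TV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Optimal Parallel Speed-up of Markov Chain Sampling when the Kernel is a Black Box}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Burn-in is widely regarded as the part of Markov chain Monte Carlo that extra processors cannot shorten. We determine how much they can shorten it when the kernel is available only through a simulator. For a reversible chain and an $M$-warm start with a computable unnormalized density ratio, we show that sampling the law at time $t$ to total variation error $\eps$ with $W$ processors takes
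\[
\Theta\Big(\min\Big\{t,\ \frac{t\ell}{\log (2W)}+\sqrt{t\ell}\Big\}\Big),\qquad \ell=\log(M/\eps),
\]
rounds. The same formula with $t=\tau\ell$ gives the optimal burn-in for relaxation time $\tau$. The upper bound is attained by a new sampler, which writes the future law as a signed combination of early laws and removes the signs by a rejection step based on backward runs. The lower bound covers all adaptive methods, including those that clone and resample chains. We also show that sampling admits no speed-up without the density ratio, or under arbitrarily small departures from reversibility. Estimation of stationary means degrades continuously instead: under a sector condition of angle $\theta\in(0,\pi/2)$, the optimal speed-up has order $(\log W)^{1-2\theta/\pi}$ until it saturates.
\end{abstract}

\section{Introduction}

\subsection{Background}

Markov chain Monte Carlo (MCMC) is routinely run on hardware with a very large number of processors. Independent chains reduce the variance of the output in proportion to their number, but each chain must still pass through its own burn-in \citep{glynn1992,rosenthal2000}. The running time is then governed by a sequential cost that does not appear to depend on the number of processors. Several methods reduce this cost for particular kernels, as reviewed in Section \ref{sec:lit}. They all use internal structure, such as an accept--reject step, a smooth drift or known metastable sets. This leaves a basic question open. Given only a program that performs one step of the chain, can parallel computation produce a draw from the target in fewer steps than the chain needs to mix, and what is the largest possible gain? We answer both parts up to absolute constants.

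\subsection{Problem Setup}\label{sec:setup}

Let $P$ be a Markov kernel with stationary law $\pi$. Let $\mu$ be an initial law with density $h=d\mu/d\pi$. Norms and inner products refer to $\pi$ unless stated otherwise.

An algorithm with $W$ processors and $T$ rounds makes at most $W$ queries in each round. A query is either \textsc{Start}, which returns a fresh draw from $\mu$, or \textsc{Step}$(x)$, which returns a fresh draw from $P(x,\cdot)$. Here $x$ can be any state returned in an earlier round. The queries may be any randomized function of all earlier answers, and computation between rounds is free. Thus an algorithm may branch, kill, restart and resample chains at will. At every returned state it may evaluate an unnormalized density of $\pi$, and any further function specified below. It knows the numerical parameters of the problem, but not $P$ or the state space. We consider three tasks.
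\begin{enumerate}
\item[(FF)] \emph{Fast-forwarding.} Output a returned state whose law is within total variation distance $\eps$ of $\mu P^t$.
\item[(SS)] \emph{Stationary sampling.} Do the same with $\pi$ in place of $\mu P^t$.
\item[(ME)] \emph{Mean estimation.} Given evaluations of a function $f$ with values in $[0,1]$, estimate $\pi(f)$ to within $\eps$ with probability at least $3/4$.
\end{enumerate}
The \emph{depth} of a task is the least $T$ for which one algorithm solves it on every instance in a given class. Direct simulation solves (FF) in $t+1$ rounds.

\subsection{Related literature}\label{sec:lit}

One line of work studies many independent chains \citep{glynn1992,rosenthal2000,brown2024}. The recent survey of \citet{fernandez2026} records the prevailing view that the number of chains controls the variance, while their length controls the initialization bias. Couplings can remove this bias \citep{jacob2020}, but they need more than a simulator, and one must wait for the coupled chains to meet.

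A second line accelerates a single chain by opening up its kernel. Prefetching \citep{brockwell2006} gains a factor $\log_2W$ for Metropolis--Hastings by evaluating the target along all possible accept--reject sequences. Fixed-point iterations give larger gains for single-site, Langevin and random walk Metropolis chains under structural conditions \citep{liu2022,anari2024,grazzi2025}. The parallel replica method uses known metastable sets \citep{aristoff2015}. None of these applies to a general black-box kernel.

On the negative side, \citet{pozza2024} proved that multiproposal kernels with $W$ proposals improve the spectral gap by at most a factor $W$. For random walk proposals and log-concave targets they showed that the gain is at most polylogarithmic. They suggest looking for better parallel schemes outside that framework. Round lower bounds are also known for log-concave sampling \citep{dogariu2026} and diffusion sampling \citep{kou2026}, where the oracle describes the target rather than a given chain.

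Our proofs use several existing ideas. The Chebyshev approximation of a monomial goes back to \citet{newman1976} and \citet{carne1985}; see \citet{sachdeva2014}. It also underlies quantum fast-forwarding \citep{apers2019}. Rejection sampling from a signed mixture with known densities is due to \citet{bignami1971}. Combining forward and backward computations to estimate transition probabilities appears in \citet{banerjee2015}. For non-reversible chains we use Faber polynomials on the numerical range, as \citet{beckermann2005} did for linear solvers, and the fractional random walk of \citet{gorenflo1998}.

\subsection{Our contribution}

We propose \textbf{F}ast-forwarding by \textbf{A}cceptance of \textbf{S}igned \textbf{T}rajectories (FAST), a sampler that applies to every reversible kernel. It produces a draw close to $\mu P^t$ although none of its trajectories need be nearly as long as $t$. We prove that its depth is optimal up to an absolute constant, simultaneously in $t$, $W$, the accuracy and the warmness of the start. To our knowledge, it is the first black-box sampler whose depth is of smaller order than that of direct simulation. We then show that both of its structural assumptions are needed. Finally, we find the optimal depth of mean estimation for non-reversible chains under a sector condition, where a continuum of exponents appears.

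\section{Method}

\subsection{Forward and backward runs}

Suppose that $P$ is reversible. Then $\mu P^s$ has density
\begin{equation}\label{eq:rev}
P^sh(y)=\E\{h(X_s)\mid X_0=y\}.
\end{equation}
A run of length $s$ from $\mu$, which we call a forward run, therefore samples from $P^sh$. A run of length $s$ from $y$, which we call a backward run, estimates $P^sh(y)$ without bias. Both use the same simulator.

\subsection{Expansion of the law at time $t$ under reversibility}

Write $\ell=\log(M/\eps)$, where $M$ bounds $\|h\|_2^2$. Fix an integer $D\ge1$ and set
\[
r=\lceil 4t\ell/D^2\rceil,\qquad n=\lfloor t/r\rfloor,\qquad s=t-rn .
\]
Let $\mathsf T_j$ be the $j$th Chebyshev polynomial, and let $S_n$ be a sum of $n$ independent uniform signs. Define $q$, $w_j$ and $K$ by
\begin{equation}\label{eq:q}
q(\lambda)=\lambda^s\,\E\big[\mathsf T_{|S_n|}(\lambda^r)\mathbf 1\{|S_n|\le D\}\big]=\sum_{j=0}^Dw_j\lambda^{s+jr},\qquad K=\sum_{j=0}^D|w_j| .
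\end{equation}
Lemma \ref{lem:poly} shows that $q$ approximates $\lambda^t$ on $[-1,1]$, has degree $O(t\ell/D+D)$, and satisfies $K\le e^D$. The lag $r$ separates the degree of $q$ from the size of its coefficients. Now put
\begin{equation}\label{eq:vg}
v=\sum_jw_jP^{s+jr}h,\qquad g=K^{-1}\sum_j|w_j|P^{s+jr}h .
\end{equation}
The signed density $v$ is close to $P^th$. The probability density $g$ can be sampled by a short forward run, and $|v|\le Kg$.

\subsection{FAST sampler}

Let $\widetilde h$ be any positive multiple of $h$. A \emph{signed run from $x$} draws $j$ with probability $|w_j|/K$ and takes $s+jr$ steps from $x$. It returns the endpoint and the sign of $w_j$. The sampler is given in Algorithm \ref{alg:fast}.

\begin{algorithm}[ht]
\caption{Fast-forwarding by Acceptance of Signed Trajectories (FAST)}\label{alg:fast}
\begin{algorithmic}
\State [Step 1] Set $D=\lfloor\min\{(\log W)/7,\,2\sqrt{t\ell}\}\rfloor$ and compute the weights in \eqref{eq:q}. Set $N=\lceil2K\log(2/\eps)\rceil$ and $R=\lceil64K^2M/\eps^2\rceil$.
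\State [Step 2] In parallel, draw $N$ states from $\mu$ and make one signed run from each. Call the endpoints $Y_1,\dots,Y_N$, and discard the signs.
\State [Step 3] In parallel, make $R$ independent signed runs from each $Y_i$, with endpoints $Z_{ik}$ and signs $\sigma_{ik}$. Accept $Y_i$ independently with probability
\[
\widehat\rho_i=\frac{\big\{\sum_k\sigma_{ik}\widetilde h(Z_{ik})\big\}_+}{\sum_k\widetilde h(Z_{ik})},\qquad\text{where }0/0=0 .
\]
\State [Step 4] Output the accepted $Y_i$ of smallest index, or $Y_1$ if none is accepted.
\end{algorithmic}
\end{algorithm}

\paragraph{Exact acceptance probabilities.} Each $Y_i$ has density $g$. Accepting it with probability $v_+/(Kg)$ would give a draw with density proportional to $v_+$, at an acceptance rate close to $1/K$. Thus the negative weights cost processors but no rounds.

\paragraph{Estimated acceptance probabilities.} By \eqref{eq:rev}, the two sums in $\widehat\rho_i$ estimate $v/K$ and $g$ up to a common factor, which cancels. The ratio always lies in $[0,1]$. It may be inaccurate where $g$ is small, but such states are rarely proposed. Lemma \ref{lem:acc} makes this precise without any lower bound on $g$.

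\section{Theoretical analysis}

We first state the conditions used below.

\begin{assumption}\label{a:warm}
The start is $M$-warm, in the sense that $\|h\|_2^2\le M$.
\end{assumption}
\begin{assumption}\label{a:rev}
The kernel $P$ is reversible with respect to $\pi$.
\end{assumption}
\begin{assumption}\label{a:h}
A positive multiple $\widetilde h$ of $h$ can be evaluated at every returned state.
\end{assumption}
\begin{assumption}\label{a:sec}
For every complex $\varphi\in L^2(\pi)$ with mean zero, $\mathcal E(\varphi)=\langle(I-P)\varphi,\varphi\rangle$ satisfies
\[
\re\mathcal E(\varphi)\ge\|\varphi\|_2^2/\tau,\qquad|\im\mathcal E(\varphi)|\le\tan\theta\,\re\mathcal E(\varphi).
\]
\end{assumption}

\begin{remark}
Assumption \ref{a:h} holds when $\mu$ and $\pi$ have densities known up to constants. Assumption \ref{a:warm} puts no bound on $d\pi/d\mu$, so importance sampling from $\mu$ is not available. Assumption \ref{a:sec} combines a Poincar\'e inequality with the usual sector condition, and will replace Assumption \ref{a:rev} in Theorem \ref{thm:2}. We say that a reversible chain has \emph{relaxation time at most $\tau$} if $\|P\varphi\|_2\le(1-1/\tau)\|\varphi\|_2$ for all $\varphi$ with mean zero.
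\end{remark}

The main result is expressed through
\[
\Psi(t)=\min\Big\{t,\ \frac{t\ell}{\log(2W)}+\sqrt{t\ell}\Big\}.
\]

\begin{theorem}\label{thm:1}
Let $M\ge4$, $0<\eps\le1/400$ and $W\ge1$. Under Assumptions \ref{a:warm}--\ref{a:h}, the following hold with absolute constants $c,C>0$.
\begin{enumerate}
\item[(i)] {\bf Fast-forwarding.} For every integer $t\ge1$, the better of FAST and direct simulation solves {\rm(FF)} in at most $C\Psi(t)$ rounds. FAST is needed only when $\log W\ge7\ell$.
\item[(ii)] {\bf Optimality.} Every algorithm that solves {\rm(FF)} needs at least $c\Psi(t)$ rounds.
\item[(iii)] {\bf Optimal burn-in.} For chains with relaxation time at most $\tau$, where $\tau\ge18$, the depth of {\rm(SS)} lies between $c\Psi(\tau\ell)$ and $C\Psi(\tau\ell)$.
\end{enumerate}
The lower bounds hold even when $\pi$ is uniform on a finite set and $h\le M$ pointwise.
\end{theorem}

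So the best speed-up is of constant order while $W$ is polynomial in $M/\eps$. It then grows like $(\log W)/\ell$, and it saturates at $\sqrt{t/\ell}$. The next theorem shows what happens when an assumption is dropped.

\begin{theorem}\label{thm:2}
Let $M\ge3$ and suppose that Assumption \ref{a:warm} holds.
\begin{enumerate}
\item[(i)] {\bf No speed-up without the density ratio.} Consider reversible chains with relaxation time at most $\tau$, where $\tau\ge2$, and suppose that $\widetilde h$ is unavailable. Then {\rm(SS)} has depth at least $(\tau-1)\log\{1/(2\eps)\}$ for every $W$.
\item[(ii)] {\bf No speed-up without reversibility.} For every $\theta\in(0,\pi/2)$ there is $\eps_\theta>0$ with the following property. Under Assumptions \ref{a:h} and \ref{a:sec} with $\tau\ge4$, if $\eps\le\eps_\theta$, then {\rm(SS)} has depth at least $\tau/16$ for every $W$.
\item[(iii)] {\bf Fractional speed-up for means.} Fix $\theta\in(0,\pi/2)$ and $\eps\in(0,1/6)$, and put $\beta=1-2\theta/\pi$. Under Assumption \ref{a:sec}, with $\widetilde h$ unavailable and $W\ge\tau\ge\tau_0$, the depth of {\rm(ME)} is of order
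\[
\frac{\tau}{(\log W)^{\beta}}+\tau^{1/(1+\beta)} .
\]
Here $\tau_0$ and the implied constants depend only on $\theta$, $M$ and $\eps$.
\end{enumerate}
\end{theorem}

Both theorems are proved in Appendix \ref{app:proof}.

\section{Example}

Let $\pi$ be a posterior with unnormalized density $\widetilde\pi$. Let $\mu$ be a tractable approximation with density $\widetilde\mu$, for instance an under-dispersed Gaussian with $\chi^2(\mu\|\pi)\le M-1$. Then $\widetilde h=\widetilde\mu/\widetilde\pi$, and $P$ may be any reversible sampler, such as random-scan Gibbs or Metropolized Hamiltonian Monte Carlo with full momentum refreshment. Suppose that $\TV(\mu P^t,\pi)\le\eps/2$, and regard $M$ and $\eps$ as fixed. With $W=t^{\gamma}$ processors, for any fixed $\gamma>0$, Theorem \ref{thm:1}(i) gives an $\eps$-accurate posterior draw in $O(t/\log t)$ rounds. No spectral gap is needed. By Theorem \ref{thm:1}(iii), no black-box method improves this order for all chains with polynomially many processors.

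\section{Discussion}

When only a mean is wanted, the signed weights can be applied directly to the observed values of $f$, and no backward run is needed. This dual construction is given in Appendix \ref{app:dual}. It explains why estimation tolerates non-reversibility while sampling does not.

Our results are worst-case statements about depth, and we have not tuned the constants or run numerical experiments. A speed-up by a large factor $k$ needs a number of processors exponential in $k\ell$, and Theorem \ref{thm:1} shows that this cannot be avoided in the black-box model. The lower bounds do not cover methods that evaluate transition probabilities or control the randomness inside the kernel. The sharp constant in Theorem \ref{thm:1}, and the dependence on $M$ and $\eps$ in Theorem \ref{thm:2}(iii), remain open.

\appendix
\renewcommand{\thelemma}{B\arabic{lemma}}

\section{Dual construction for non-reversible chains}\label{app:dual}

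Work under Assumption \ref{a:sec}, and put $\alpha=1+\beta=2-2\theta/\pi\in(1,2)$. For $0<\delta\le1/2$, define the compact convex set
\[
\cC_\delta=\{z\in\mathbb C:\ |z|\le1,\ |\arg(1-z)|\le\theta,\ \re z\le1-\delta\}.
\]
Algorithm \ref{alg:mean} uses a polynomial that is small on $\cC_\delta$ in place of $q$.

\begin{algorithm}[ht]
\caption{Signed extrapolation of a mean under a sector condition}\label{alg:mean}
\begin{algorithmic}
\State [Step 1] Set $\eta=\eps/(10\sqrt M)$ and $C_1=13\log(1+2/\eta)$. For an integer $D\ge2C_1$, set $\delta=(C_1/D)^\alpha$ and $r=2\tau\delta$.
\State [Step 2] Take $p(z)=\sum_{j=0}^Dw_jz^j$ from Lemma \ref{lem:faber}. Set $K=\sum_j|w_j|$ and $T=\lceil2rD+\log(4K/\eps)\rceil$.
\State [Step 3] Each processor draws $j$ with probability $|w_j|/K$, and then $n\sim{\rm Poisson}(rj)$. If $n<T$, it runs $n$ steps from $\mu$ and reports $K\sgn(w_j)f(X_n)$. Otherwise it reports $0$.
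\State [Step 4] Output the average of the $W$ reports.
\end{algorithmic}
\end{algorithm}

\section{Theoretical justification}\label{app:proof}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:poly}
The polynomial in \eqref{eq:q} satisfies
\[
\sup_{|\lambda|\le1}|q(\lambda)-\lambda^t|\le2e^{-2\ell},\qquad K\le e^D,\qquad s+Dr\le8t\ell/D+2D .
\]
\end{lemma}
\begin{proof}
Expanding $\cos^n\xi=\E\cos(S_n\xi)$ gives $z^n=\E\,\mathsf T_{|S_n|}(z)$. Since $|\mathsf T_j|\le1$ on $[-1,1]$, the approximation error is at most $\Pr(|S_n|>D)$. This is zero if $n=0$. Otherwise Hoeffding's inequality and $n\le D^2/(4\ell)$ bound it by $2e^{-2\ell}$.

The recursion $\mathsf T_{j+1}=2z\mathsf T_j-\mathsf T_{j-1}$ shows that the absolute coefficients of $\mathsf T_j$ sum to at most $(1+\sqrt2)^j\le e^j$. Hence $K\le e^D$. Finally, $s+Dr\le r(D+1)\le(4t\ell/D^2+1)2D$.
\end{proof}

\begin{lemma}\label{lem:acc}
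Under Assumptions \ref{a:warm}--\ref{a:h}, let $a(y)=g(y)\E(\widehat\rho_1\mid Y_1=y)$. Then
\[
\|Ka-P^th\|_1\le2e^{-2\ell}\sqrt M+2K\sqrt{M/R}.
\]
\end{lemma}
\begin{proof}
Since $\widehat\rho_1$ does not depend on the scale of $\widetilde h$, take $\widetilde h=h$. Given $Y_1=y$, put
\[
\widehat g=R^{-1}\sum_kh(Z_{1k}),\qquad\widehat v=R^{-1}\sum_k\sigma_{1k}h(Z_{1k}).
\]
Their conditional means are $g(y)$ and $v(y)/K$. Each has conditional variance at most $b(y)/R$, where $b=K^{-1}\sum_j|w_j|P^{s+jr}(h^2)$. By stationarity, $\pi(b)=\|h\|_2^2\le M$.

We have $0\le\widehat\rho_1\le1$ and $\widehat\rho_1\widehat g=\widehat v_+$, including when $\widehat g=0$. Therefore
\[
|g\widehat\rho_1-v_+/K|=|\widehat\rho_1(g-\widehat g)+\widehat v_+-v_+/K|\le|\widehat g-g|+|\widehat v-v/K| .
\]
Take conditional expectations and integrate against $\pi$. The Cauchy--Schwarz inequality gives $\|a-v_+/K\|_1\le2\sqrt{M/R}$. As $P^th\ge0$, the spectral theorem and Lemma \ref{lem:poly} give
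\[
\|v_+-P^th\|_1\le\|\{q(P)-P^t\}h\|_2\le2e^{-2\ell}\sqrt M.\qedhere
\]
\end{proof}

The lower bounds use the following reduction. A \emph{level chain} consists of a kernel $Q$ on a finite set of levels, a stationary law $\omega$ with positive rational entries, and an initial law $\mu_0$. In its \emph{tree game}, each query creates a new node. \textsc{Start} creates a root with a level drawn from $\mu_0$. \textsc{Step} creates a child of a chosen earlier node, with a level drawn from $Q$ given the level of the parent. The algorithm does not see the levels. At each node it sees only the value of a specified function of the level, which will be $\mu_0/\omega$, $f$, or a constant. In a sampling task it outputs a node, and it is judged by the law of that node's level.

\begin{lemma}\label{lem:hide}
Fix one of the classes in Theorems \ref{thm:1} and \ref{thm:2}, and a level chain that satisfies the conditions defining it. If an algorithm solves a task on that class with $W$ processors and $T$ rounds, then the same task can be solved in the tree game with the same $W$ and $T$. It is enough that the algorithm succeed on instances with $\pi$ uniform on a finite set.
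\end{lemma}
\begin{proof}
Choose $V$ so that every $V\omega_i$ is an integer, and replace level $i$ by a layer of $V\omega_i$ states. For $x$ in layer $i$ and $y$ in layer $j$, set
\[
P(x,y)=\frac{Q(i,j)}{V\omega_j},\qquad\mu(x)=\frac{\mu_0(i)}{V\omega_i}.
\]
Then $\pi$ is uniform and $h(x)=\mu_0(i)/\omega_i$. The kernel $P$ acts as $Q$ on functions of the level and vanishes on their orthogonal complement. It therefore inherits reversibility, the bound on the relaxation time, and Assumption \ref{a:sec} with $\tau\ge1$.

Label the $V$ states by independent uniform points of $[0,1]$. Each query can be answered by drawing a level and then a uniform state in its layer. The probability that some state is returned twice is at most $(WT)^2/(V\min_i\omega_i)$. Until that happens, every answer carries a fresh uniform label that is independent of the levels. So, outside this event, the run can be coupled to a tree game in which the algorithm generates the labels itself. The guarantee holds for almost every labelling, and hence after averaging over labellings. The tree game does not depend on $V$, so letting $V\to\infty$ proves the claim.
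\end{proof}

\begin{lemma}\label{lem:forest}
Consider a fixed rooted forest of height at most $T$ with at most $WT$ edges. Let the edges carry independent centred variables, each taking values in an interval of length $2$. Let $\Sigma_v$ be their sum along the path from the root to $v$. There is an absolute constant $C_0$ such that, for all $x\ge0$,
\[
\Pr\Big[\max_v|\Sigma_v|>C_0\sqrt{T\{x+\log(2W)\}}\Big]\le e^{-x}.
\]
\end{lemma}
\begin{proof}
Call a node \emph{$j$-marked} if its depth is a positive multiple of $2^j$ and it has a descendant $2^j$ generations below it. Choose one such downward path from each $j$-marked node. These paths are edge-disjoint, so there are at most $WT/2^j$ such nodes.

For a node $v$ of depth $n\ge1$, let $v_j$ be its ancestor at depth $2^j(\lfloor n/2^j\rfloor-1)_+$. Then $v_0$ is the parent of $v$. With $J=\lfloor\log_2T\rfloor$, the node $v_{J+1}$ is the root. For each $j$, either $v_j$ and $v_{j+1}$ are both the root, or $v_j$ is $j$-marked and $v_{j+1}$ lies $2^j$ or $2^{j+1}$ generations above it.

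Put $i=J-j$. As $v$ varies, there are at most $2WT/2^j\le W2^{i+2}$ nontrivial sums $\Sigma_{v_j}-\Sigma_{v_{j+1}}$, each with at most $2^{j+1}$ terms. Let
\[
y_j^2=2^{j+2}\{x+\log(W2^{2i+4})\}.
\]
By Hoeffding's inequality, the probability that one of these sums exceeds $y_j$ in absolute value is at most $2^{-i-1}e^{-x}$. So, with probability at least $1-e^{-x}$, every $v$ satisfies
\[
|\Sigma_v|\le2+\sum_{j=0}^Jy_j\le2+\sum_{i\ge0}\sqrt{4T2^{-i}\{x+\log W+(2i+4)\log2\}}.
\]
The right side is at most $C_0\sqrt{T\{x+\log(2W)\}}$.
\end{proof}

For integers $k,m\ge1$, put $d=km$ and $b=1/(2m+1)$. On the levels $\{0,\dots,4d-1\}$, let $Q^\pm$ move up with probability $(1\pm b)/2$ and down otherwise. A move that would leave the set is replaced by staying put. Let $\cA=\{i<d\}$, $\cB=\{i\ge3d\}$ and $\mu_0=\omega(\cdot\mid\cA)$.

\begin{lemma}\label{lem:hard}
{\rm(a)} Both $Q^+$ and $Q^-$ are reversible level chains with relaxation time at most $18m^2$. For $Q^+$, we have $\omega(\cA)\ge e^{-3k}/4$ and $\omega(\cB)\ge1/4$. For $Q^-$, the same holds with $\cA$ and $\cB$ exchanged.

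{\rm(b)} There is an absolute $c_0>0$ with the following property. Consider either tree game with $\mu_0/\omega$ visible, and suppose that
\begin{equation}\label{eq:Tsmall}
T\le c_0\max\Big\{km,\ \frac{k^2m^2}{k+\log(2W)}\Big\}.
\end{equation}
Then the probability that any node has its level in $\cB$ is at most $e^{-3k}/32$.
\end{lemma}
\begin{proof}
(a) Detailed balance gives $\omega_i\propto(1+1/m)^{\pm i}$. The masses of the four quarters of the level set form a geometric sequence with ratio $(1+1/m)^{\pm d}$, and $(1+1/m)^d\le e^k$. This gives the bounds on $\omega$. The eigenvalues other than $1$ are $\sqrt{1-b^2}\cos\{\pi j/(4d)\}$ for $1\le j<4d$ \citep[Section XVI.3]{feller1968}. Their moduli are at most $1-b^2/2\le1-1/(18m^2)$.

(b) Take $c_0\le1$. If $T\le km$, no node can reach $\cB$. So assume that $T\le c_0k^2m^2/\{k+\log(2W)\}$.

The algorithm sees only whether a node lies in $\cA$. Call a node a \emph{gate} if it has level $2d$ and none of its strict ancestors does. Call a node \emph{deep} if it is a gate or a descendant of one. Nodes that are not deep have level below $2d$. Give each of the $WT$ query slots two independent increments $\xi,\xi'\in\{-1,1\}$, each with mean $\pm b$. A \textsc{Step} query uses $\xi'$ if its argument is deep, and $\xi$ otherwise.

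Consider a modified game, with the same randomness, in which every deep node is reported to lie outside $\cA$. In this game, the whole forest and its set of deep nodes are independent of the array $\xi'$. For a deep node $v$, let $\Sigma_v'$ be the sum of the $\xi'$ along the path from its gate. Condition on the forest, and apply Lemma \ref{lem:forest} to the deep nodes with $x=3k+\log32\le7k$. With probability at least $1-e^{-3k}/32$,
\[
\max_v|\Sigma'_v|\le bT+C_0\sqrt{7T\{k+\log(2W)\}}\le\big(c_0/2+C_0\sqrt{7c_0}\big)d<d,
\]
provided that $c_0$ is small enough.

On this event the two games coincide, by induction on the rounds. Indeed, each deep node $v$ has true level $2d+\Sigma_v'\in(d,3d)$. No move from such a level is blocked, and the report that $v$ lies outside $\cA$ is correct. In particular, no node lies in $\cB$.
\end{proof}

The last two lemmas concern $\alpha=2-2\theta/\pi$ and the sets $\cC_\delta$ of Appendix \ref{app:dual}.

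\begin{lemma}\label{lem:faber}
Let $0<\eta\le1$ and $0<\delta\le1/2$, and let $D$ be an integer with $D\delta^{1/\alpha}\ge13\log(1+2/\eta)$. There is a real polynomial $p$ of degree $D$ with $p(1)=1$ and $|p|\le\eta$ on $\cC_\delta$, whose absolute coefficients sum to at most $20^D$.
\end{lemma}
\begin{proof}
Let $\Phi$ map the complement of $\cC_\delta$ conformally onto $\{|w|>1\}$, with $\Phi(\infty)=\infty$ and $\Phi'(\infty)>0$. Put $G=\log|\Phi|$. Since $\cC_\delta$ lies in the unit disc, $G(z)\ge\log|z|$ for $|z|>1$.

On the region $\{0<|z-1|<3,\ |\arg(z-1)|<\pi-\theta\}$, compare $G$ with the harmonic function
\[
(\log2)\re\{(z-1)/3\}^{1/\alpha}.
\]
This function vanishes on the two straight sides, because $(\pi-\theta)/\alpha=\pi/2$. On the circular arc it is at most $\log2\le G$. The maximum principle gives $G(1+\delta)\ge(\log2)\delta^{1/\alpha}/3$. Harnack's inequality on the disc with centre $1+\delta$ and radius $2\delta$ then gives
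\[
G(1)\ge G(1+\delta)/3\ge\delta^{1/\alpha}/13.
\]

Let $F_D$ be the $D$th Faber polynomial of $\cC_\delta$. Its coefficients are real by symmetry. For a compact convex set, $|F_D-\Phi^D|\le1$ on the boundary and in the exterior \citep{kovari1967}. Hence $|F_D|\le2$ on $\cC_\delta$, and $|F_D(1)|\ge e^{DG(1)}-1\ge2/\eta$. Take $p=F_D/F_D(1)$.

Since $|p|\le1$ on $[-1/2,1/2]\subset\cC_\delta$, its coefficients in the basis $\mathsf T_j(2z)$ are bounded by $2$. The absolute coefficients of $\mathsf T_j(2z)$ sum to at most $5^j$. So those of $p$ sum to at most $2(D+1)5^D\le20^D$.
\end{proof}

Write $(1-z)^\alpha=\sum_{j\ge0}c_jz^j$. Then $c_0=1$, $c_1=-\alpha$, $c_j>0$ for $j\ge2$, and $\sum_jc_j=\sum_jjc_j=0$. (From here on, $c_0$ denotes this coefficient only in Lemma \ref{lem:stable}.) Let $\zeta$ equal $1$ with probability $1/\alpha$, and $1-j$ with probability $c_j/\alpha$ for $j\ge2$. It has mean zero. Let $H(x,y)=\Pr(\zeta=y-x)$ on $\mathbb Z$.

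For $L\ge2$, let $\kappa(x)=\min\{\max(x,0),L\}$. For distinct $i,j\in\{0,\dots,L\}$, define
\[
F(i,j)=\sum_{\kappa(x)=i,\ \kappa(y)=j}H(x,y),\qquad Q(i,j)=F(i,j)/m_i,
\]
where $m_0=m_L=L$ and $m_i=1$ otherwise. The remaining probability is placed on the diagonal of $Q$.

\begin{lemma}\label{lem:stable}
The kernel $Q$ has stationary law $\omega_i=m_i/(3L-1)$. It satisfies Assumption \ref{a:sec} with angle $\theta$ whenever $\tau\ge C_\theta L^\alpha$, where $C_\theta$ depends only on $\theta$.
\end{lemma}
\begin{proof}
At each interior level, the inflow and outflow of $F$ both equal $1$. At levels $0$ and $L$ they both equal $1/\alpha$, since $\E\zeta=0$. So $Q$ is a Markov kernel and $\omega$ is stationary.

The form $\mathcal E(\varphi)$ is unchanged when a constant is added to $\varphi$, so assume that $\varphi(0)=0$. Put $\psi=\varphi\circ\kappa$ and $u(x)=\psi(x)-\psi(x-1)$. Then $u$ is supported on $\{1,\dots,L\}$. Let $e_j$ be the coefficients of $(1-z)^{\alpha-2}$, and let $U=e*u$. Since $e_j\to0$, we have $U(x)\to0$ as $x\to\infty$. The factorization $(1-z)^\alpha=(1-z)^2(1-z)^{\alpha-2}$ gives
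\[
(I-H)\psi(x)=-\alpha^{-1}\sum_{j\ge0}c_j\psi(x+1-j)=-\alpha^{-1}\{U(x+1)-U(x)\}.
\]
Write $\widehat u(\xi)=\sum_xu(x)e^{-{\rm i}x\xi}$. Summation by parts yields
\begin{align*}
(3L-1)\mathcal E(\varphi)&=\sum_x(I-H)\psi(x)\,\overline{\psi(x)}=\frac1\alpha\sum_xU(x)\overline{u(x)}\\
&=\frac1{2\pi\alpha}\int_0^{2\pi}(1-e^{-{\rm i}\xi})^{\alpha-2}|\widehat u(\xi)|^2\,d\xi .
\end{align*}
The multiplier is integrable because $\alpha>1$. Its modulus is $\{2\sin(\xi/2)\}^{\alpha-2}$, and its argument is $(\alpha-2)(\pi-\xi)/2\in[-\theta,\theta]$. This proves the sector bound. It also shows that
\[
\int_0^{2\pi}\{2\sin(\xi/2)\}^{\alpha-2}|\widehat u|^2\,d\xi\le C'_\theta L\re\mathcal E(\varphi).
\]

For $i<j$, we have $\varphi(j)-\varphi(i)=\sum_{i<x\le j}u(x)$. The Fourier transform of the indicator of $(i,j]$ is bounded by $\min\{L,1/\sin(\xi/2)\}$. Moreover,
\[
\int_0^{2\pi}\{2\sin(\xi/2)\}^{2-\alpha}\min\{L,1/\sin(\xi/2)\}^2\,d\xi\le C''_\theta L^{\alpha-1}.
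\]
Parseval's identity and the Cauchy--Schwarz inequality now give $|\varphi(j)-\varphi(i)|^2\le C_\theta L^\alpha\re\mathcal E(\varphi)$. The same bound therefore holds for the variance of $\varphi$ under $\omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

\begin{proof}[Proof of (i)]
Note that $e^\ell\ge1600$, so $\ell>7$. Direct simulation uses $t+1$ rounds. If $\log W<7\ell$, then $\Psi(t)\ge t/8$ and there is nothing more to prove. Suppose that $\log W\ge7\ell$.

\emph{Processors.} By Lemma \ref{lem:poly}, $R\le65e^{2D}M/\eps^2$ and $N\le3e^D/\eps$. Hence
\[
NR\le195e^{3D+3\ell}\le e^{3D+4\ell}\le W.
\]

\emph{Rounds.} The integer $D$ is at least half of $\min\{(\log W)/7,2\sqrt{t\ell}\}$. FAST uses at most $1+2(s+Dr)\le1+16t\ell/D+4D$ rounds, which is $O(t\ell/\log W+\sqrt{t\ell})$.

\emph{Accuracy.} By \eqref{eq:rev}, each $Y_i$ has density $g$. It is accepted with probability $a_0=\pi(a)$, and given acceptance it has density $a/a_0$. Lemma \ref{lem:acc} and the choice of $R$ give $\|Ka-P^th\|_1\le\eps/2$. It follows that $|Ka_0-1|\le\eps/2$ and
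\[
\|a/a_0-P^th\|_1\le|1-Ka_0|+\|Ka-P^th\|_1\le\eps .
\]
The $N$ trials are independent. Given that one is accepted, the output therefore has density $a/a_0$, which is within total variation $\eps/2$ of $\mu P^t$. The probability that none is accepted is at most $e^{-N/(2K)}\le\eps/2$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $k_0$ be the largest integer such that $4e^{3k_0}\le M$ or $16e^{3k_0}\le1/\eps$. Then $k_0\ge1$ and $\ell/17\le k_0\le\ell$. If the first inequality holds, use $Q^+$ and put $\nu=1/4$. Otherwise use $Q^-$ and put $\nu=e^{-3k}/4$. For every $k\le k_0$ and $m\ge1$, Lemma \ref{lem:hard}(a) then gives
\begin{equation}\label{eq:inst}
\max_i\frac{\mu_0(i)}{\omega_i}\le\min(M,4e^{3k}),\qquad\omega(\cB)\ge\nu\ge e^{-3k}/4,\qquad\eps\le\nu/4 .
\end{equation}

If $t<144$, the bound follows from $T\ge1$. Otherwise take
\[
k=\min(k_0,\lfloor t/144\rfloor),\qquad m=\big\lfloor\sqrt{t/(144k)}\big\rfloor\ge1.
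\]
Then $t/576\le km^2\le t/144$, and
\[
\TV(\mu_0Q^t,\omega)\le\tfrac12\sqrt{4e^{3k}}\,e^{-t/(18m^2)}\le e^{-13k/2}\le\nu/4 .
\]
Thus $\mu_0Q^t(\cB)\ge3\nu/4$. Under \eqref{eq:Tsmall}, the output of the tree game lies in $\cB$ with probability at most $\nu/8$, so its error exceeds $\eps$. By Lemma \ref{lem:hide}, every algorithm that solves (FF) must violate \eqref{eq:Tsmall}.

If $k=k_0$, the right side of \eqref{eq:Tsmall} is at least a constant times
\[
\max\Big\{\sqrt{t\ell},\ \frac{t\ell}{\ell+\log(2W)}\Big\}\ge\Psi(t)/3 .
\]
If $k<k_0$, then $km\ge k\ge t/288\ge\Psi(t)/288$.
\end{proof}

\begin{proof}[Proof of (iii)]
For $t=\lceil\tau\ell\rceil$, we have $\TV(\mu P^t,\pi)\le\frac12\sqrt Me^{-\ell}\le\eps/2$. Part (i) with accuracy $\eps/2$ gives the upper bound.

For the lower bound, use the chain chosen in (ii) with $k=k_0$ and $m=\lfloor\sqrt{\tau/18}\rfloor\ge1$. Its relaxation time is at most $\tau$. By \eqref{eq:inst} and Lemmas \ref{lem:hide} and \ref{lem:hard}, every algorithm that solves (SS) must violate \eqref{eq:Tsmall}. Since $k$ is of order $\ell$ and $km^2$ is of order $\tau\ell$, the claim follows as in (ii).
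\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

\begin{proof}[Proof of (i)]
Take two levels, switch between them with probability $1/(2\tau)$, and start at level $0$. The relaxation time is $\tau$, and $\|h\|_2^2=2$. Nothing is visible in the tree game, so the choice of the output node is independent of the levels. That node has depth at most $T$, so it has level $0$ with probability at least $\{1+(1-1/\tau)^T\}/2$. Hence $(1-1/\tau)^T\le2\eps$. Now use $-\log(1-1/\tau)\le1/(\tau-1)$ and Lemma \ref{lem:hide}.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\gamma=2/\tau\le1/2$, and take levels $(x,z)\in\{-1,1\}^2$. In one step, $x$ is redrawn uniformly with probability $\gamma$. Independently, with probability $\gamma$, $z$ is redrawn with mean $\delta$ times the old value of $x$. Call this kernel $Q_\delta$. Solving for the stationary means of $x$, $z$ and $xz$ gives
\[
\omega(x,z)=\frac{1+\chi xz}4,\qquad\chi=\frac{(1-\gamma)\delta}{2-\gamma}\in[\delta/3,\delta/2].
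\]

The kernel $Q_0$ is reversible for the uniform law and has spectral gap $\gamma$. The entries of $I-Q_\delta$, $Q_\delta-Q_0$ and $\omega-1/4$ are $O(\gamma)$, $O(\delta\gamma)$ and $O(\delta)$ respectively, with absolute constants. So, for $\varphi$ with mean zero under $\omega$,
\[
\re\mathcal E(\varphi)\ge\gamma\{1-O(\delta)\}\|\varphi\|_2^2,\qquad|\im\mathcal E(\varphi)|=O(\delta\gamma)\|\varphi\|_2^2 .
\]
Thus Assumption \ref{a:sec} holds for all $\delta\le\delta_\theta$, where $\delta_\theta\in(0,1)$ depends only on $\theta$. Choose $\delta\in[\delta_\theta/2,\delta_\theta]$ so that $\chi$ is rational.

Start from $\mu_0=\omega(\cdot\mid x=1)$. Then $h=2\cdot\mathbf 1\{x=1\}$, so only $x$ is visible, and the evolution of $x$ does not depend on $z$. Condition on all values of $x$ and on the randomness of the algorithm. This fixes the output node. Its root has a $z$ value with mean $\chi$, and $z$ is redrawn along its path with probability at most $\gamma T$. If $T\le\tau/16$, then $\gamma T\le1/8$, and the output satisfies
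\[
\E z\ge\chi(1-\gamma T)-\delta\gamma T\ge\delta/6 .
\]
Under $\omega$ the mean of $z$ is zero, so the total variation error is at least $\delta/12$. By Lemma \ref{lem:hide}, we may take $\eps_\theta=\delta_\theta/25$.
\end{proof}

\begin{proof}[Proof of (iii)]
\emph{Upper bound.} Run Algorithm \ref{alg:mean}, and let $A=I-P$ act on functions with mean zero. Let $z$ lie in the numerical range of $A$. Then $|e^{-rz}|\le e^{-2\delta}\le1-\delta$.

The map $z\mapsto1-e^{-rz}$ sends the right half-plane to itself and preserves the positive axis. By the Schwarz--Pick lemma, it does not increase the hyperbolic distance to that axis. This distance is an increasing function of $|\arg z|$, so $|\arg(1-e^{-rz})|\le\theta$. Therefore $e^{-rz}\in\cC_\delta$.

The theorem of \citet{crouzeix2017} states that, for an entire function $F$ and a bounded Hilbert space operator $A$, the norm $\|F(A)\|$ is at most $1+\sqrt2$ times the supremum of $|F|$ on the numerical range of $A$. Hence $\|p(e^{-rA})\|\le(1+\sqrt2)\eta$.

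Without the truncation in Step 3, each report would have mean
\[
\pi(f)+\langle p(e^{-rA})\{f-\pi(f)\},h\rangle,
\]
which is within $(1+\sqrt2)\eta\sqrt M\le\eps/4$ of $\pi(f)$. Truncation changes the mean by at most
\[
K\Pr\{{\rm Poisson}(rD)\ge T\}\le Ke^{2rD-T}\le\eps/4 .
\]
Each report is bounded by $K\le20^D$. By Chebyshev's inequality, the algorithm solves (ME) if $W\ge16\cdot400^D/\eps^2$.

Take $D=\lfloor\min\{(\log W)/7,\tau^{1/\alpha}\}\rfloor$. Since $\log400<7$, both this requirement and $D\ge2C_1$ hold when $W\ge\tau\ge\tau_0$. The number of rounds is
\[
T=O(\tau D^{1-\alpha}+D)=O\{\tau(\log W)^{-\beta}+\tau^{1/\alpha}\}.
\]

\emph{Lower bound.} Use the chain of Lemma \ref{lem:stable} with $L=\lfloor(\tau/C_\theta)^{1/\alpha}\rfloor\ge2$, started at level $0$. Then $\|h\|_2^2<3$. The functions $f\equiv0$ and $f=\mathbf 1\{i=L\}$ have means that differ by more than $1/3>2\eps$. Run their tree games with the same randomness. They agree unless a node of level $L$ is created. By Lemma \ref{lem:hide}, a successful algorithm must create such a node with probability at least $1/2$ in the game with $f\equiv0$. In that game the forest is independent of the levels.

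The chain moves up by at most one level per step, so $T\ge L$. We may assume that $T\le\tau\le W$, since otherwise the claimed bound is immediate. From an interior level $i$ the chain moves to $\kappa(i+\zeta)$. Attach an independent copy of $\zeta$ to every edge. If an ancestral path reaches $L$, consider its last visit to $0$ before it first does so. The next level is $1$, and the following increments sum to $L-1$.

For $0<\lambda\le1$,
\[
\E e^{\lambda\zeta}=1+\alpha^{-1}e^\lambda(1-e^{-\lambda})^\alpha\le\exp(e\lambda^\alpha).
\]
There are at most $WT^2\le W^3$ segments of ancestral paths, each of length at most $T$. Apply Chernoff's bound with $\lambda=\{(L-1)/(2eT)\}^{1/\beta}\le1$. A union bound gives
\[
\frac12\le W^3\exp\{-\lambda(L-1)/2\}=W^3\exp\Big[-\frac12\Big\{\frac{(L-1)^\alpha}{2eT}\Big\}^{1/\beta}\Big].
\]
Hence $T\ge c_\theta L^\alpha/(\log W)^\beta$ for some $c_\theta>0$. Together with $T\ge L$ and the choice of $L$, this proves the lower bound.
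\end{proof}

\end{document}
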